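\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.6em,itemsep=2pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\om}{\boldsymbol\omega}
\newcommand{\mm}{\mathfrak m}
\newcommand{\st}{\mathfrak s}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\sD}{\mathsf D}
\newcommand{\sa}{\mathsf a}
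\newcommand{\sx}{\mathsf x}
\newcommand{\Hi}{\mathrm H}
\newcommand{\vv}{\mathrm v}

\title{\bfseries The Sharp Dini Threshold for Blow-Up of\\ Axisymmetric Euler Without Swirl\\ via a Cascade of Hill's Vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Axisymmetric Euler flows without swirl are globally regular when the initial vorticity is compactly supported and of class $C^{1/3}$. Bang and Cheskidov recently constructed a vorticity that lies in every $C^\alpha$, $\alpha<1/3$, and blows up in finite time. We locate the transition on the finer scale of logarithmic Dini conditions. If the modulus of continuity $\mm$ of the initial vorticity satisfies
\[
\int_0^1\frac{\mm(h)}{h^{1/3}\log^\gamma(e/h)}\frac{\dd h}h<\infty
\]
with $\gamma\le1$, then the solution is global. Conversely, we construct a single compactly supported vorticity, smooth away from one point, which satisfies this condition for every $\gamma>1$ and blows up. The same exponent is sharp for logarithmic weakenings of Danchin's condition $\omega_0/r\in L^{3,1}$.

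The singularity is produced by a sequence of shrinking Hill's vortices. Each is formed abruptly from a thin filament, persists for many turnover times, and is then destroyed. No reflection symmetry is imposed.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the unforced Euler equations on $\R^3$,
\begin{equation}\label{eq:euler}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u|_{t=0}=u_0,
\end{equation}
with vorticity $\om=\operatorname{curl}u$. We ask how regular an axisymmetric flow without swirl can be at time zero if it later becomes singular.

\subsection{Local theory and continuation}

Data in $C^{1,\alpha}\cap L^2$, $0<\alpha<1$, have a unique classical solution on a maximal interval $[0,T_*)$. By the Beale--Kato--Majda criterion \cite{BKM84}, in its H\"older form \cite[Theorem~4.2.3]{Che95}, $T_*<\infty$ implies
\begin{equation}\label{eq:bkm}
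\int_0^{T_*}\|\om(t)\|_{L^\infty}\dd t=\infty.
\end{equation}

\subsection{Axisymmetry and global regularity}

For a velocity $u=u^r(r,z)\mathbf e_r+u^z(r,z)\mathbf e_3$ we have $\om=\omega\mathbf e_\theta$, and the relative vorticity $q=\omega/r$ is transported:
\[
\partial_tq+u\cdot\nabla q=0.
\]
By a \emph{datum} we mean a divergence-free $u_0\in L^2$ of this form with $\om_0\in C_c^\alpha(\R^3)$ for some $\alpha\in(0,1)$.

Smooth data give global solutions \cite{UY68,SY94}. Danchin \cite{Dan07} showed that $q_0\in L^{3,1}$ suffices, which covers $\alpha>1/3$. Shao, Wei, and Zhang \cite{SWZ26} reached $q_0\in L^{3,\infty}$, and with it the endpoint $\alpha=1/3$. For vorticity that is merely bounded, $L^{3,1}$ cannot be replaced by $L^{3,s}$ with $s>1$ \cite{KJ22,BC26a}. That obstruction is instantaneous and does not occur for classical solutions.

\subsection{Blow-up below the exponent \texorpdfstring{$1/3$}{1/3}}

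The first singular solutions in this class, for small $\alpha$, are due to Elgindi \cite{Elg21}; see also \cite{EGM21}. C\'ordoba, Mart\'inez-Zoroa, and Zheng \cite{CMZ25} gave a multiscale construction that is smooth away from a point. Each fixed $\alpha<1/3$ was reached by Shkoller \cite{Shk26}, Chen \cite{Chen26}, and Shao, Wei, Zhang, and Zhang \cite{SWZZ26}. The closest result to ours is that of Bang and Cheskidov \cite{BC26b}, who found one singular datum in
\begin{equation}\label{eq:class}
L^2(\R^3)\cap\bigcap_{0<\alpha<1/3}C^{1,\alpha}(\R^3)\cap C^\infty(\R^3\setminus\{0\}).
\end{equation}
This settles the question on the scale of powers. On the logarithmic scale a wide gap remains: along a sequence of lengths $h=e^{-N}$, the $1/3$-H\"older quotient of their vorticity is $\exp(N^{1-o(1)})$.

\subsection{Main results}

Let $\mm(h)=\sup_{|x-y|\le h}|\om_0(x)-\om_0(y)|$, and let $q_0^*$ be the decreasing rearrangement of $|q_0|$. For $\gamma\in\R$ consider the conditions
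\begin{align}
\int_0^1\frac{\mm(h)}{h^{1/3}\log^\gamma(e/h)}\frac{\dd h}h&<\infty,\tag{$\mathrm D_\gamma$}\label{eq:Dg}\\
\int_0^1\frac{V^{1/3}q_0^*(V)}{\log^\gamma(e/V)}\frac{\dd V}V&<\infty.\tag{$\mathrm L_\gamma$}\label{eq:Lg}
\end{align}
The first defines the logarithmic Besov space $B^{1/3,-\gamma}_{\infty,1}$. The second is the Lorentz--Zygmund condition $q_0\in L^{3,1}(\log L)^{-\gamma}$. Danchin's theorem corresponds to $\gamma=0$.

\begin{theorem}[Sharp Dini threshold]\label{thm:main}
\leavevmode
\begin{enumerate}
\item If $\gamma\le1$, every datum satisfying \eqref{eq:Dg} or \eqref{eq:Lg} has a global classical solution.
\item There is a datum in the class \eqref{eq:class} which satisfies both \eqref{eq:Dg} and \eqref{eq:Lg} for every $\gamma>1$, and for which $T_*<\infty$ and \eqref{eq:bkm} holds.
\end{enumerate}
\end{theorem}

Both parts follow from a quantitative statement. With $\|g\|_{L^{3,1}}=\int_0^\infty V^{-2/3}g^*(V)\dd V$, put
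\[
\cD(N)=\int_{e^{-N}}^1\frac{\mm(h)}{h^{1/3}}\frac{\dd h}h,\qquad
\cW(N)=\|q_0\mathbf 1_{\{r\ge e^{-N}\}}\|_{L^{3,1}}.
\]

\begin{theorem}[Quantitative form]\label{thm:quant}
\leavevmode
\begin{enumerate}
\item Every datum satisfies $\cW\le C(1+\cD)$, with $C$ depending on the datum. The solution is global if
\begin{equation}\label{eq:osgood}
\int_0^\infty\frac{\dd N}{1+\cW(N)}=\infty.
\end{equation}
\item There is a datum in the class \eqref{eq:class} with $T_*=1$ and
\begin{equation}\label{eq:growth}
\cD(N)\le CN\exp\bigl(C\sqrt{\log N}\,\log\log N\bigr),\qquad N\ge3.
\end{equation}
\end{enumerate}
\end{theorem}

Part (i) is a short refinement of \cite{Dan07,SWZ26}. The main contribution is part (ii).

\begin{remark}[Mean H\"older quotients]
The ratio $\cD(N)/N$ is the mean of $\mm(h)/h^{1/3}$ over the first $N$ logarithmic scales. It is bounded for $C^{1/3}$ vorticity. By Theorem~\ref{thm:quant}, a mean of size $O(\log N)$ still forces global regularity, whereas a mean of size $N^{o(1)}$ allows blow-up. For the datum of \cite{BC26b}, this mean is $\exp(N^{1-o(1)})$ along a sequence, so \eqref{eq:Dg} fails for every $\gamma$.
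\end{remark}

\begin{remark}[What is not decided]
The exponent $\gamma=1$ is exact, but we do not know whether the Osgood condition \eqref{eq:osgood} itself is optimal, because of the factor $N^{o(1)}$ in \eqref{eq:growth}. Our conditions are also integrated over scales. The theorems do not determine the critical exponent for pointwise bounds $\mm(h)\lesssim h^{1/3}\log^\gamma(e/h)$.
\end{remark}

\subsection{Outline of the construction}

If $A(t)$ is the accumulated stretching, the proof of Theorem~\ref{thm:quant}(i) gives $A'\lesssim1+\cD(CA)$. To come close to equality, we make the vorticity at depth $N$ generate strain at nearly its maximal rate for about $N$ of its own turnover times. Hill's spherical vortex can do this: it is stable, and it compresses the axis at its front stagnation point at a constant rate.

As in \cite{KJ22,CMZ25,BC26a,BC26b}, our data are sums of components of widely separated sizes, and each component feels the larger ones as a linear straining flow. As in \cite{BC26b}, the components start as very slender filaments. Three further ingredients are needed.

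\emph{Switching.} The outer strain must turn a filament into a ball in less than one turnover time, then almost vanish for a long time, and finally destroy the ball just as quickly. We produce such strain histories with auxiliary trains of weak rings of both signs. Their combined effect is a discretization of Liouville's equation, whose M\"obius symmetry keeps the errors from growing (Section~\ref{sec:switch}).

\emph{Spreading along the axis.} Nesting these components in the initial datum would force the inner ones to be too short for \eqref{eq:growth}. Instead, they start on axial intervals whose lengths decrease slowly, and the preceding Hill's vortex nests them. It overtakes axis particles at a constant rate and then attracts them exponentially. Equally spaced particles therefore end up equally spaced on a logarithmic scale (Section~\ref{sec:hill}).

\emph{Tuning.} The parameters of each component depend on the flow that it will meet. We choose them by Schauder's theorem, and then verify inductively that the fixed point behaves as intended (Section~\ref{sec:cascade}).

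\subsection{Notation}

We write $\sD=\operatorname{diag}(1,1,-2)$ and identify points of the axis with their heights. A function $A$ is \emph{$\delta$-increasing} if $A(t)\ge A(t')-\delta$ whenever $t'\le t$. In Sections~\ref{sec:hill}--\ref{sec:cascade}, the constants $c,C$ and those in $\lesssim$, $\sim$, and $O(\cdot)$ depend only on fixed profiles and cutoffs. The parameters $K$ and $j_0$ are taken large after these have been fixed.

\section{Velocity estimates and global regularity}\label{sec:velocity}

\subsection{The Biot--Savart law}

Regard an axisymmetric function $q$ also as a function on $\R^4\times\R$, and let $\psi=(-\Delta_{\R^5})^{-1}q$. The velocity $u[q]$ with vorticity $rq\mathbf e_\theta$ has the classical representation
\begin{equation}\label{eq:bs}
u^r=-r\partial_z\psi,\qquad u^z=2\psi+r\partial_r\psi.
\end{equation}
We call $\st=u^r/r=-\partial_z\psi$ the \emph{strain rate}. On the axis $\partial_zu^z=-2\st$, and
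\begin{equation}\label{eq:kernel}
\st(0)=-\frac3{8\pi}\int_{\R^3}\frac{r^2z}{|x|^5}\,q\dd x.
\end{equation}
Set $\Lambda[q]=\|\nabla\psi\|_{L^\infty}$. Given a point $Z$ of the axis and an axisymmetric field $w$, let
\[
[w]_x=\frac{|w^r(x)|}r+\frac{|w^z(x)-w^z(Z)|}{|x-Z|},
\]
where the quotients are understood as limits along the radial direction or the axis when their denominators vanish.

\begin{lemma}[Kernel bounds]\label{lem:kernel}
We have
\begin{equation}\label{eq:riesz}
|\nabla\psi(x)|\lesssim\int_{\R^3}\frac{|q(y)|}{|x-y|^2}\dd y\lesssim\|q\|_{L^{3,1}}.
\end{equation}
If $|q|\le Q$ and $\|q\|_{L^1(\R^3)}\le QV$, then $u=u[q]$ satisfies the following.
\begin{enumerate}
\item $[u]_x\lesssim\Lambda[q]\lesssim QV^{1/3}$.
\item $\Lambda[q]\lesssim QR$ if $r\le R$ on $\supp q$, and $\Lambda[q]\lesssim Q(V/R)^{1/2}$ if $r\ge R$ on $\supp q$.
\item $|u(x)|\lesssim QV^{2/3}+Q(Vr)^{1/2}$ and $[u]_x\lesssim Q(V/r)^{1/2}$.
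\item $[\nabla\psi]_{C^{1/2}}\lesssim QV^{1/6}$ and $[u-\st(Z)\sD(x-Z)]_x\lesssim QV^{1/6}|x-Z|^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound \eqref{eq:riesz} for $\st$ goes back to \cite{SY94,Dan07}. Let $U_\beta(x)=\int_{\R^3}|q(y)||x-y|^{-\beta}\dd y$, and let $\varphi$ be the angle between the horizontal parts of $x$ and $y$. The volume element of $\R^5$ is a constant multiple of $(r_y\sin\varphi)^2$ times that of $\R^3$, and $r_y\sin\varphi\le|x-y|$. Hence
\[
|\psi|\lesssim U_1,\qquad|\nabla\psi|\lesssim U_2,\qquad[\nabla\psi]_{C^{1/2}}\lesssim\sup U_{5/2}.
\]
By rearrangement, $U_2\lesssim\|q\|_{L^{3,1}}$ and $U_\beta\lesssim QV^{1-\beta/3}$. Together with \eqref{eq:bs} and $\partial_r\psi(Z)=0$, this gives \eqref{eq:riesz}, (i), and (iv).

The integral of $|x-y|^{-2}$ in $y_3$ is $\pi/|x'-y'|$, where primes denote horizontal parts. This gives the first bound in (ii). The integral of $r_y|x-y|^{-2}$ in the angle is at most $2\pi/d$, where $d$ is the distance in the $(r,z)$ plane. Since $\iint|q|\dd r\dd z\le QV/R$ in the second case, planar rearrangement gives the second bound.

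For (iii), split $q$ at $r_y=r/2$. By (ii), the outer part contributes $O(Q(V/r)^{1/2})$ to $\nabla\psi(x)$. The inner part contributes $O(Q\min\{r,V/r^2\})$, which is no larger. This proves the bound for $|u|$. The bound for $[u]_x$ follows from it when $r^3\ge V$, and from (i) otherwise.
\end{proof}

\begin{lemma}[Nearly affine trajectories]\label{lem:track}
Let $Z(t)$ be an axis trajectory of a smooth axisymmetric field $u$ without swirl, and let $x(t)$ be another trajectory, with $x-Z=(r,z)$. Suppose that $A\in C^1$ is $1$-increasing and
\[
\int_{t_0}^{t_1}[u-A'\sD(x-Z)]_{x(t)}\dd t\le\eta\le1.
\]
Put $\bar r=r(t_0)e^{A-A(t_0)}$ and $\bar z=z(t_0)e^{-2(A-A(t_0))}$. Then, on $[t_0,t_1]$,
\[
|\log(r/\bar r)|\le\eta\quad\text{if }r(t_0)>0,\qquad|z-\bar z|\lesssim\eta(\bar r+|\bar z|).
\]
\end{lemma}

\begin{proof}
Call the integrand $\mathfrak e$. Then $|(\log r-A)'|\le\mathfrak e$ and $|(ze^{2A})'|\le\mathfrak e\,(re^{2A}+|z|e^{2A})$. Earlier values of $re^{2A}$ are at most a constant times its present value, so Gronwall's inequality applies.
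\end{proof}

\subsection{The Osgood criterion}

\begin{proof}[Proof of Theorem~\ref{thm:quant}(i)]
Constants here depend on the datum. Since $\om_0$ vanishes on the axis, $|q_0|\le\mm(r)/r$. The part of $q_0$ in $\{e^{-k-1}\le r\le e^{-k}\}$ is supported in a set of volume $O(e^{-2k})$, so its $L^{3,1}$ norm is $O(e^{k/3}\mm(e^{-k}))$. Summing gives $\cW\lesssim1+\cD$.

Let $A(t)=\int_0^t\|\st\|_{L^\infty}$. Up to time $t$, the distance of a particle from the axis changes by a factor of at most $e^{A(t)}$. Split $q_0$ at $r=e^{-N}$ and transport both parts. By \eqref{eq:riesz}, the outer part contributes $O(\cW(N))$ to $\st$. The inner part is supported in $\{r\le e^{A-N}\}$ and bounded by $Ce^{(1-\alpha)A}r^{\alpha-1}$. Its contribution is at most
\[
Ce^{(1-\alpha)A}\int_{|y'|\le e^{A-N}}\frac{|y'|^{\alpha-1}}{|x'-y'|}\dd y'\lesssim e^{A-\alpha N}.
\]
Taking $N=A/\alpha$ yields $A'\lesssim1+\cW(A/\alpha)$. Under \eqref{eq:osgood}, $A$ is bounded on bounded time intervals. Since $\|\om(t)\|_{L^\infty}\le e^{A(t)}\|\om_0\|_{L^\infty}$, the solution is global.
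\end{proof}

\section{Hill's vortex in a weak external field}\label{sec:hill}

\subsection{Variational stability}

Hill's vortex is $q_\Hi=\mathbf 1_{B_1}$, with
\[
\psi_\Hi=\frac16-\frac{|x|^2}{10}\quad(|x|\le1),\qquad\psi_\Hi=\frac1{15|x|^3}\quad(|x|\ge1).
\]
On the positive axis, its velocity $v_\Hi=2\psi_\Hi$ is strictly decreasing, and $\st_\Hi(z)=\frac15\min\{z,z^{-4}\}$. The mean of $u_\Hi^z$ over $B_1$ is $v_\Hi(1)=2/15$. Outside $B_1$ we have $u_\Hi^z\le\frac2{15}|x|^{-3}$.

Let $\mathcal E=\frac12\|u[q]\|_{L^2}^2$ and $\mathcal I=\int r^2q\dd x$. We use two published results. The first is the inequality of Feng and \v Sver\'ak \cite[Section~2]{FS15},
\begin{equation}\label{eq:fs}
\|u[q]\|_{L^\infty}\lesssim\|q\|_{L^\infty}^{1/2}\|q\|_{L^1}^{1/4}\|r^2q\|_{L^1}^{1/4}.
\end{equation}
The second is due to Choi \cite{Cho24} and builds on \cite{FT81,AF86}.

\begin{lemma}[Choi]\label{lem:choi}
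For each $\varepsilon>0$ there is $\eta>0$ with the following property. Let $q$ be axisymmetric and compactly supported, with
\[
0\le q\le1,\qquad\int q\le|B_1|,\qquad
\int_{\{q<1\}}q+|\mathcal E[q]-\mathcal E[q_\Hi]|+|\mathcal I[q]-\mathcal I[q_\Hi]|\le\eta.
\]
Then $\|q-q_\Hi(\cdot+c\,\mathbf e_3)\|_{L^1}\le\varepsilon$ for some $c\in\R$.
\end{lemma}

This is the combination of the compactness theorem for maximizing sequences and the uniqueness theorem for maximizers in \cite{Cho24}, with a large upper bound on the mass. Those theorems give convergence of translates to $q_\Hi$ in $L^1(r^2\dd x)$. The bounds $0\le q\le1$ and $\int q\le|B_1|$ upgrade this to convergence in $L^1$.

Fix a small absolute constant $\varepsilon$, as required in the proof below. Then fix a smooth axisymmetric profile $f_\Hi$, compactly supported in $B_1(-\mathbf e_3)\cap\{r>0\}$, which satisfies the hypotheses of Lemma~\ref{lem:choi} with $\eta/2$ and is within $\varepsilon$ of $\mathbf 1_{B_1(-\mathbf e_3)}$ in $L^1$. The origin is the front pole of this ball.

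\subsection{Persistent strain and the flow on the axis}

\begin{setup}[A perturbed vortex]\label{set:hill}
Let $K$ be large and $K^9\le T\le e^{K/10}$. On $[0,T]$, let $q$ be smooth, axisymmetric, and transported by
\[
u[q]-u[q](0)+a(t)\sD x+w,
\]
where $w$ is smooth, divergence-free, and axisymmetric without swirl, and $w(t,0)=0$. Assume that $q(0)$ is a rearrangement of $f_\Hi$ supported in $B_3\cap\{z\le1\}$, and that
\[
\|q(0)-f_\Hi\|_{L^1}+\int_0^T|a|\le K^{-1/3},\qquad|w|\le e^{-K}\quad\text{on }B_{e^K}.
\]
\end{setup}

\begin{proposition}[Compression and spreading]\label{prop:hill}
Under Setup~\ref{set:hill} the following hold.
\begin{enumerate}
\item On $[0,T]$ we have $\supp q\subset B_{CT}$ and $\frac1{10}\le\st[q](0)\le\frac14$.
\item Suppose also that $|\partial_zw^z|\le e^{-K}$ on the axis in $B_{e^K}$ for $t\le K^9$. Let $\sx(y)$ be the position at time $K^9$ of the axis particle starting at $y$. Then, for $-\frac14\le y\le K^{17/2}$,
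\[
\sx'(y)\sim\sx'(0)+|\sx(y)|,\qquad|\sx(y)|\le e^{-K^3}.
\]
For $|y|\le\frac14$ we have $|\log\sx'(y)-\log\sx'(0)|\lesssim|y|^{1/2}+e^{-K/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $u=u[q]$ and $\st=\st[q]$.

\emph{Shape.} As long as $\mathcal I\le2\mathcal I[q_\Hi]$, \eqref{eq:fs} gives $|u|\lesssim1$, and hence $\supp q\subset B_{CT}$. Self-induced motion and vertical translation conserve $\mathcal E$ and $\mathcal I$. Thus, as in \cite[Lemma~2.2]{BC26b},
\[
\mathcal E'=-a\int u\cdot\sD u+\int u\cdot(w\times\om),\qquad\mathcal I'=2a\mathcal I+2\int rqw^r.
\]
Since $\int rq\lesssim1$, the terms containing $w$ are $O(e^{-K})$. Both quantities therefore stay within $o(1)$ of their values for $f_\Hi$ as $K\to\infty$, on all of $[0,T]$. By Lemma~\ref{lem:choi}, $q(t)$ is within $\varepsilon$ in $L^1$ of a Hill's vortex centered at some height $-c(t)$. By \eqref{eq:fs} and Lemma~\ref{lem:kernel}(i), the two velocities and the two strain rates differ by $O(\varepsilon^{1/4})$ uniformly.

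\emph{Position.} We use a localized center of mass; see \cite{CJ23} for related estimates of the shift. Fix $\chi\in C_c^\infty$ equal to $z$ on $B_5$, and let $d=-|B_1|^{-1}\int q\chi$. While $c\in[0,2]$, we have $d=c+O(\varepsilon)$, and the transport equation gives
\[
d'=v_\Hi(d)-v_\Hi(1)+O(\varepsilon^{1/4})+O(|a|).
\]
For small $\varepsilon$, the first three terms together point towards $d=1$ whenever $|d-1|\ge1/40$. The last has a small integral. Also $d(0)=1+O(\varepsilon)$, and $c$ cannot jump by more than $O(\varepsilon)$, because $q$ is continuous in $L^1$. Hence $|c-1|\le1/10$ on $[0,T]$.

The explicit formulas now give (i). For small $\varepsilon$ they also give
\begin{equation}\label{eq:signs}
\st\gtrsim1\text{ on the axis segment }[-\tfrac13,5],\qquad
u^z(x)-u^z(0)\le-\tfrac1{12}\text{ for }z\ge2.
\end{equation}
Along a trajectory let $\tilde z=z\exp(2\int_0^ta)=z(1+o(1))$. Then $\tilde z'\le-1/20$ whenever $z\ge2$ and $x\in B_{e^K}$. In particular, $\supp q\subset\{z\le3\}$ at all times. By \eqref{eq:kernel} and the bound on $\mathcal I$,
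\begin{equation}\label{eq:far}
|\st|\lesssim z^{-4}\quad\text{on the axis for }z\ge4.
\end{equation}

\emph{The axis flow.} Let $z(t,y)$ be the axis trajectory, for $t\le K^9$. Then
\[
\partial_t\log\partial_yz=-2\st(z)-2a+O(e^{-K}),\qquad
\partial_t\log|z|=-\frac2z\int_0^z\st-2a+O(e^{-K}).
\]
If $-\frac14\le y\le4$, then \eqref{eq:signs} keeps $z$ in $[-\frac13,5]$, and $|z/y|$ decays exponentially at a fixed rate. Since $[\st]_{C^{1/2}}\lesssim1$, we obtain the last assertion of (ii) for all these $y$. In particular, $\sx'(y)\sim\sx'(0)$ and $|\sx(y)|\sim|y|\sx'(0)$.

If $4<y\le K^{17/2}$, the particle reaches $z=4$ by time $CK^{17/2}$. At that moment $\partial_yz\sim1$, by \eqref{eq:far} and $\tilde z'\le-1/20$. Afterwards $z$ decays exponentially, and $\partial_t\log(\partial_yz/z)=O(z^{1/2}+e^{-K})$. Hence $\sx'(y)\sim\sx(y)\ge\sx(4)\sim\sx'(0)$. In both cases $|\sx(y)|\le e^{-K^3}$.
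\end{proof}

\section{Ring trains and strain switches}\label{sec:switch}

Throughout this section $K$ is large, $\kappa=K^{-1}$, and $\epsilon=K^{-3}$.

\subsection{The response of a ring train}

Fix a nonzero $f\in C_c^\infty(\{r>0,\ z>0\})$ with $f\le0$. Let $k(Y)$ be the strain rate that $f(e^{-Y}r,e^{2Y}z)$ generates at the origin. By \eqref{eq:kernel}, $0<k(Y)\lesssim e^{-5|Y|}$. After multiplying $f$ by a constant and composing it with one of these linear maps, we may assume $\int k=1$ and $\int Yk=0$. The \emph{train profile} is
\begin{equation}\label{eq:train}
F_K(r,z)=\int_{|\sigma|\le K^2}e^{-2\kappa|\sigma|}f(e^\sigma r,e^{-2\sigma}z)\dd\sigma.
\end{equation}
Its support has volume $O(K^2)$. On the support, $r^2z\sim1$ and $|F_K|+|r\partial_rF_K|+|z\partial_zF_K|\lesssim1$. After the deformation $e^{Y\sD}$, it generates the strain rate
\begin{equation}\label{eq:conv}
\int_{|\sigma|\le K^2}e^{-2\kappa|\sigma|}k(Y-\sigma)\dd\sigma
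=e^{-2\kappa|Y|}\bigl(1+O(\kappa^2)\bigr)+O(\kappa e^{-|Y|})+O(e^{-2K}).
\end{equation}
Indeed, removing the truncation costs $O(e^{-2K})$. For $Y\ge0$, replacing $e^{-2\kappa|\sigma|}$ by $e^{-2\kappa\sigma}$ costs $O(\kappa e^{-Y})$, and $\int e^{2\kappa\sigma}k(\sigma)\dd\sigma=1+O(\kappa^2)$. The case $Y\le0$ is analogous.

Consider a triple $(A,\theta,p)$ consisting of a strain $A\in C^1[0,1]$, an \emph{anchor time} $\theta$, and a \emph{strength} $p\in\R$. Put $Y=A-A(\theta)$. The triple is \emph{admissible} if
\begin{equation}\label{eq:adm}
A\text{ is $1$-increasing}\qquad\text{and}\qquad|p|\int_0^1e^{-2\kappa|Y|}\dd t\le10\epsilon.
\end{equation}
A function $b$ is a \emph{response} to the triple if
\begin{equation}\label{eq:response}
\kappa b=p\Bigl[e^{-2\kappa|Y|}\bigl(1+O(\kappa^2)\bigr)+O(\kappa e^{-|Y|})\Bigr]+O(e^{-K}).
\end{equation}
Lemma~\ref{lem:train} will show that a train with an admissible triple generates such a strain rate in the Euler flow. The rest of this section concerns only functions of time.

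\subsection{A discrete Liouville equation}

For a function $y$ on $[0,S]$, write $h_y(s)=\int_0^se^{-2y}$. If $m+1/h_y(S)>0$, put
\[
y^{(m)}=y+\log(1+mh_y),\qquad\text{so that}\qquad\frac1{h_{y^{(m)}}}=\frac1{h_y}+m.
\]
This is the classical solution of Liouville's equation $\partial_m\partial_sy=e^{-2y}$. A similar explicit structure underlies the model problem of \cite{Elg21}. Since $(1/h)'$ does not depend on $m$, only one number has to be controlled.

\begin{lemma}[Stability]\label{lem:liouville}
Let $y_0,\dots,y_l\in C^1[0,S]$ vanish at $0$, and put $X_i=1/h_{y_i}(S)$. Suppose that
\[
y_{i+1}'=y_i'+p_ie^{-2y_i}+e_i,\qquad(p_i/X_i)^2+\|e_i\|_{L^1}\le\eta\le\tfrac14\qquad(0\le i<l).
\]
Then
\begin{equation}\label{eq:Xrec}
X_{i+1}=e^{O(\eta)}(X_i+p_i).
\end{equation}
If moreover $l\eta\lesssim\delta$, $y_0=\bar y^{(m_0)}+O(\delta)$ for some continuous $\bar y$, and $X_l=e^{O(\delta)}(m+1/h_{\bar y}(S))$, then $y_l=\bar y^{(m)}+O(\delta)$.
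\end{lemma}

\begin{proof}
Write $h_i=h_{y_i}$ and $\bar h=h_{\bar y}$. Integration gives $y_{i+1}=y_i^{(p_i)}+O(\eta)$. Hence
\[
1/h_{i+1}=e^{O(\eta)}(1/h_i+p_i),\qquad h_{i+1}'/h_{i+1}^2=e^{O(\eta)}h_i'/h_i^2.
\]
The first relation gives \eqref{eq:Xrec}. The second gives $h_l'/h_l^2=e^{O(\delta)}\bar h'/\bar h^2$. Integrating this from $s$ to $S$ and adding $X_l$, we find $1/h_l=e^{O(\delta)}(m+1/\bar h)$. Therefore $h_l'=e^{O(\delta)}\bar h'(1+m\bar h)^{-2}$, as claimed.
\end{proof}

\subsection{The switch}

A switch consists of $M$ positive trains, which build a sharp pulse with slowly decaying tails, and $M$ negative trains, which remove the tail on one side.

\begin{setup}[A switch at time $\theta$]\label{set:switch}
Let $0<\tau<\theta<1$ with $\log(1/\tau)\le3K^{1/10}$. Let $M$ be the least integer with $(1+\epsilon)^{-M}\le\kappa^2\tau$, so that $M\epsilon\lesssim K^{1/10}$. Put
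\[
\mu_i=(1+\epsilon)^{i-M},\qquad\nu_i=\tfrac12(1+\epsilon)^{-i}\qquad(0\le i\le M).
\]
Given $A^0,\dots,A^{2M}\in C^1[0,1]$, define for $0\le i<M$
\begin{equation}\label{eq:strengths}
(\theta_i,p_i)=\Bigl(\theta-\tau,\frac{\mu_{i+1}-\mu_i}\tau\Bigr),\qquad
(\theta_{M+i},p_{M+i})=\Bigl(\theta,\lambda_i\frac{\nu_{i+1}-\nu_i}\tau\Bigr),
\end{equation}
where $\lambda_i$ is the point of $[\frac12,2]$ nearest to
\begin{equation}\label{eq:feedback}
\frac{\mathcal X[A^{M+i}]}{\nu_i/\tau+\mathcal X[A^0]},\qquad
\mathcal X[A]=\Bigl(\int_\theta^1e^{-2\kappa(A-A(\theta))}\dd t\Bigr)^{-1}.
\end{equation}
\end{setup}

\begin{proposition}[Abrupt stop]\label{prop:switch}
Under Setup~\ref{set:switch}, let $A^0$ be $\frac12$-increasing, with oscillation at most $\kappa$ on $[\theta-\tau,\theta]$. Suppose that $(A^{i+1}-A^i)'$ is a response to $(A^i,\theta_i,p_i)$ whenever this triple and all earlier ones are admissible. Then all $2M$ triples are admissible, and $\mathcal B=A^{2M}-A^0$ satisfies:
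\begin{enumerate}
\item $\mathcal B$ is $K^{-1/2}$-increasing, and $\int_\theta^1|\mathcal B'|\le K^{-1/2}$;
\item $\mathcal B(\theta)-\mathcal B(\theta-\tau)\ge K/3$;
\item $\int_0^\theta\exp\bigl(A^{2M}(t)-A^{2M}(\theta)\bigr)\dd t\lesssim\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\sa_i=\kappa A^i$ and $\delta=K^{-19/10}$, so that $M\epsilon\kappa^2\lesssim\delta\ll\kappa$.

\emph{The model.} Let $\tilde\sa$ equal $\sa_0-\sa_0(\theta-\tau)$ before $\theta-\tau$, zero on $[\theta-\tau,\theta]$, and $\sa_0-\sa_0(\theta)$ afterwards. Then $\sa_0=\tilde\sa+\mathrm{const}+O(\kappa^2)$. Introduce the time variable
\[
\xi(t)=\frac1\tau\int_{\theta-\tau}^te^{-2\sgn(t'-\theta)\tilde\sa(t')}\dd t',
\]
for which $\xi(\theta)=1$ and $|\xi|\le2/\tau$. For $0\le i\le M$ let
\[
\beta_i(\xi)=\sgn(\xi)\log(1+\mu_i|\xi|).
\]
For $\xi\le1$ put $v=\frac12e^{\beta_M}\in(0,1]$ and $g=\int_\xi^1v^2\dd\xi'$. Explicitly,
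\[
g=\tfrac23(1-v^3)\quad(0\le\xi\le1),\qquad g=\tfrac56-\tfrac v2\quad(\xi\le0).
\]
For $0\le i\le M$ let
\[
\beta_{M+i}(\xi)=
\begin{cases}
\log\bigl(1+\nu_i(\xi-1)\bigr),&\xi\ge1,\\
\log v-\log\bigl(1-(\tfrac12-\nu_i)g\bigr),&\xi\le1.
\end{cases}
\]
The two definitions of $\beta_M$ differ by a constant, which is immaterial. For $0\le m\le\frac12$, the formulas for $g$ show that $(1-mg)/v$ is nonincreasing in $v$. Thus every $\beta_i$ is nondecreasing. We prove by induction that
\begin{equation}\label{eq:model}
\sa_i=\tilde\sa+\beta_i(\xi)+\mathrm{const}+O(\delta)\quad\text{on }[0,1].
\end{equation}

\emph{The error in one step.} Assume \eqref{eq:model} up to index $i$. In this step we use only that its error is $o(\kappa)$, so constants do not accumulate. Then $A^i$ is $1$-increasing. On either side of $\theta_i$, use $s=|t-\theta_i|$ as the variable, and let
\[
y_i=\sgn(t-\theta_i)\bigl(\sa_i-\sa_i(\theta_i)\bigr)\ge-\kappa.
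\]
We call this the outward increment of $\sa_i$. Let $\bar\beta\ge0$ be the outward increment of $\beta_i$. Let $\mu$ denote $\mu_i$ if $i<M$ and $\nu_{i-M}$ otherwise, so that $|p_i|\le2\epsilon\mu/\tau$. On each side,
\begin{equation}\label{eq:twoint}
\int e^{-2\bar\beta}\dd\xi\le\frac1\mu,\qquad\int e^{-K\bar\beta}\dd\xi\lesssim\frac\kappa\mu.
\end{equation}
This is immediate except on the left side when $i\ge M$. There the first integral is at most $\sup g/(1-g/2)\le10/7$. For the second, concavity in $\nu_{i-M}$ gives $\bar\beta\ge2\mu\log(1/v)$, which we use for $-2\le\xi\le1$. For $\xi<-2$ we use $\bar\beta\ge\log(1/v)-1$.

The outward increments of $\tilde\sa$ are at least $-\kappa$. Thus \eqref{eq:twoint} gives, on each side,
\[
\int e^{-2y_i}\dd s\le\frac{2\tau}\mu,\qquad\int e^{-K|y_i|}\dd s\lesssim\frac{\kappa\tau}\mu.
\]
The triple is therefore admissible. Since $e^{-2|y_i|}=e^{-2y_i}+O(\kappa e^{-K|y_i|})$, \eqref{eq:response} becomes
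\begin{equation}\label{eq:step}
\sa_{i+1}'-\sa_i'=p_ie^{-2y_i}+e_i,\qquad\|e_i\|_{L^1}\lesssim\epsilon\kappa^2.
\end{equation}
Hence Lemma~\ref{lem:liouville} applies with $\eta=C\epsilon\kappa^2$, to each group of $M$ trains and on each side of their common anchor.

\emph{Closing the induction.} Number the trains within each group by $l=0,\dots,M-1$. In each case the outward increment of the model has the form $\bar y^{(m_l)}$. By Lemma~\ref{lem:liouville}, it suffices to show that $X_l=e^{O(\delta)}\bar X_l$, where $\bar X_l=m_l+1/h_{\bar y}(S)$.

For the first group, on either side, $\bar y$ is the outward increment of $\tilde\sa$ and $m_l=\mu_l/\tau$. The case $l=0$ holds because $\mu_0|\xi|\le2\kappa^2$. The strength is $\bar X_{l+1}-\bar X_l>0$. By \eqref{eq:Xrec}, $|\log(X_l/\bar X_l)|$ increases by at most $O(\eta)$ at each step.

For the second group, on the right, $\bar y=\tilde\sa$ and $m_l=\nu_l/\tau$. The quotient in \eqref{eq:feedback} is $X_l/\bar X_l$, which is inductively close to $1$ and so equals $\lambda_l$. Then $X_l+p_{M+l}=X_l\bar X_{l+1}/\bar X_l$. Hence $X_l/\bar X_l$ changes by a factor $e^{O(\eta)}$ at each step, and $\lambda_l=1+O(\delta)$.

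For the second group, on the left, $\bar y$ is the outward increment of $\tilde\sa+\beta_M$, with $h_{\bar y}=\tau g$ and $m_l=(\nu_l-\frac12)/\tau$. At $t=0$ we have $\frac7{12}\le g\le\frac56$, so $\bar X_l\sim1/\tau$. The strengths are $(1+O(\delta))(\bar X_{l+1}-\bar X_l)$, and their absolute values sum to at most $1/\tau$. Summing \eqref{eq:Xrec} gives $|X_l-\bar X_l|\lesssim\delta/\tau$. This proves \eqref{eq:model}.

\emph{Conclusion.} We have $\mathcal B=K\beta_{2M}(\xi)+\mathrm{const}+O(K\delta)$, which gives the first part of (i). It also gives (ii), because $\beta_{2M}(1)-\beta_{2M}(0)\ge\log(17/12)>1/3$. On the left of $\theta$, we have $e^{-Ky_{2M}}\lesssim e^{-2y_{2M}}$, and the latter has integral $O(\tau)$. This is (iii).

Finally, on $[\theta,1]$ and for $i<M$,
\[
\frac{\mathrm d}{\mathrm dt}(\beta_{i+1}-\beta_i)=\frac{(\mu_{i+1}-\mu_i)\xi'}{(1+\mu_i\xi)(1+\mu_{i+1}\xi)}=(1+O(\delta))\,p_ie^{-2y_i}.
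\]
The same relation holds for the second group, with $\nu$ and $\xi-1$ in place of $\mu$ and $\xi$. Each term has $L^1$ norm $O(\epsilon)$, and $\beta_0$ and $\beta_{2M}$ have variation $O(\kappa^2)$ on $[\theta,1]$. Summing \eqref{eq:step} gives $\int_\theta^1|\mathcal B'|\lesssim KM\epsilon\delta\lesssim K^{-4/5}$.
\end{proof}

Conditions \eqref{eq:adm} and \eqref{eq:response} are invariant under $A(t)\mapsto-A(1-t)$, $\theta\mapsto1-\theta$. Applying this reflection to Setup~\ref{set:switch} defines a \emph{reversed switch at $\theta$}, with anchors $\theta+\tau$ and $\theta$. Under the reflected hypotheses, its output $\mathcal B$ is $K^{-1/2}$-increasing, and
\begin{equation}\label{eq:reversed}
\int_0^\theta|\mathcal B'|\le K^{-1/2},\qquad\mathcal B(\theta+\tau)-\mathcal B(\theta)\ge K/3.
\end{equation}

\section{The cascade}\label{sec:cascade}

We construct smooth solutions with finitely many stages $j=j_0,\dots,J$, with estimates independent of $J$.

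\subsection{Scales and initial data}

Put
\[
K_j=j^{20},\qquad G_j=e^{j^2},\qquad E_j=G_{j-1}/K_j.
\]
Stage $j$ will produce a strain comparable to $G_j$. Its duration $T_j$ and its initial axial length scale $\ell_j$ are given by
\[
T_{j_0}=1,\qquad T_{j+1}=K_j^{-4}T_j,\qquad\ell_{j_0}=e^{-K_{j_0}^8},\qquad\ell_{j+1}=K_j^{-10}\ell_j.
\]
Its vortex has vorticity of size $\Omega_j$ and persists during $[t_j^-,t_j^+]$, where
\[
\Omega_j=\frac{G_j}{T_j},\qquad t_j^-=1-\tfrac23T_j,\qquad t_j^+=1-\tfrac13T_j.
\]
We also set
\[
\tau_j=\frac1{K_j\Omega_j},\qquad s_{j_0}=0,\qquad s_{j+1}=t_j^-+\frac{K_j^9}{\Omega_j},\qquad I_j=[-\ell_j/8,K_j^8\ell_j].
\]
At time $s_j$, the components of stage $j$ will have become nested. When $j$ is clear we write $K=K_j$ and $\kappa=1/K$. Numerical comparisons below follow from these facts, valid for each fixed $C$ when $j_0$ is large:
\[
G_j^C\le e^{K/C},\qquad K^CG_{j-2}\le E_j\le G_{j-1}/C,\qquad T_j^{-1}\le G_j,\qquad\ell_{j+1}^{-1}\le e^{2K^8}.
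\]

\begin{setup}[A finite cascade]\label{set:data}
Let $M$ be as in Setup~\ref{set:switch} with $K=K_j$ and $\tau=\tau_j$. Stage $j$ has $4M+1$ components. The first $2M$ are trains with the anchors $\theta_n$ and strengths $p_n$ of a switch at $t_j^-$. The next $2M$ are trains with those of a reversed switch at $t_j^+$. The last is the vortex, with $\theta_n=t_j^-$. The index $n$ runs through all components of all stages in this order.

The free parameters of stage $j$ are:
\begin{itemize}
\item the factors $\lambda_i\in[\frac12,2]$ of both switches;
\item a number $\Sigma_j\in[G_{j-1}/50,G_{j-1}]$, and numbers $S_n$ with $|S_n-\Sigma_j|\le K^2$;
\item a function $\phi_j$ on $[-1,1]$ which is the mollification, at scale $e^{-20E_j}$, of a function on $\R$ bounded by $3E_j$.
\end{itemize}
For $j=j_0$ we take $\Sigma_j=0$ and $\phi_j=0$ instead. Put $\chi_j(z)=\int_0^ze^{\phi_j}$ and $d_j=\ell_j\chi_j'(0)$. Define
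\[
(F_n,P_n,H_n)=
\begin{cases}
\bigl(F_K,\ Kp_n,\ e^{(4M+1-i)K^3}d_j\bigr)&\text{for the $i$th train, }1\le i\le4M,\\
\bigl(f_\Hi,\ \Omega_j,\ K^{-10}d_j\bigr)&\text{for the vortex,}
\end{cases}
\]
and $\rho_n=H_ne^{-2S_n}$. With a fixed cutoff $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, set
\begin{equation}\label{eq:data}
q_{n,0}(r,z)=\vartheta(z)\frac{P_n}{\rho_n}F_n(\hat r,\hat z),\qquad
\hat r=\frac{re^{S_n}}{\rho_n\chi_j'(z)^{1/2}},\qquad\hat z=\frac{\chi_j(z)}{H_n}.
\end{equation}
\end{setup}

The sum $\sum q_{n,0}$ is smooth and compactly supported away from the axis, so it generates a global smooth solution $u$. Let $q_n$ be the transported components and $u_n=u[q_n]$. Let $\zeta(t,z)$ be the flow on the axis, and put
\[
Z(t)=\zeta(t,0),\qquad X_j(z)=\zeta(s_j,z)-Z(s_j).
\]
Define
\[
b_n=\st[q_n](Z),\qquad A_n(t)=\int_0^t\sum_{m<n}b_m,\qquad Y_n=A_n-A_n(\theta_n),\qquad\Lambda_n=\Lambda[q_n].
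\]
Thus $A_n$ is the outer strain felt by component $n$. We write $A_{<j}$ for the outer strain of the first component of stage $j$, and $\Lambda_{<j}$, $\Lambda_{\ge j}$ for the sums of $\Lambda_n$ over the indicated stages. In particular, $A_{<J+1}$ denotes the total strain at $Z$. The index of the vortex of stage $j$ is $\vv(j)$, or simply $\vv$.

\begin{lemma}[Choice of parameters]\label{lem:fixed}
The parameters can be chosen so that the following hold. The factors $\lambda_i$ obey \eqref{eq:feedback}, or its reflection, where $A^0,\dots,A^{2M}$ are the successive outer strains. The numbers $\Sigma_j$ and $S_n$ are the points of their allowed intervals nearest to
\[
A_{<j}(1-T_j)-A_{<j}(s_j)\qquad\text{and}\qquad-Y_n(s_j),
\]
respectively. The function $\phi_j$ is the mollification of $\log X_j'$, truncated at $\pm3E_j$.
\end{lemma}

\begin{proof}
The parameters range over a compact convex subset of a finite product of copies of $\R$ and $C[-1,1]$. On this set, uniform convergence of $\phi_j$ implies convergence of all derivatives. Hence the data depend continuously on the parameters in every $C^k$, and so do the solution and its flow on $[0,1]$. The stated rules therefore define a continuous map of the set into itself. Schauder's theorem gives a fixed point.
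\end{proof}

We fix these parameters. It will turn out that none of the truncations is active.

\subsection{Interaction estimates}

The map $(r,z)\mapsto\rho_n(\hat r,\hat z)$ preserves volume, and $e^{-5E_j}\le H_n\le e^{4E_j}$. Therefore, for $n$ in stage $j$,
\begin{equation}\label{eq:sizes}
\begin{gathered}
|q_n|\lesssim|P_n|/\rho_n,\qquad|\supp q_n|\lesssim K^2\rho_n^3,\qquad\sum_{\text{stage }j}|P_n|\le5K^2\Omega_j\le G_j^3,\\
\rho_n\ge e^{-3G_{j-1}},\qquad\rho_n\le e^{-K^3/2}\rho_m\quad(m<n).
\end{gathered}
\end{equation}
For $j>j_0$ we also have
\begin{equation}\label{eq:thin}
\rho_n\le e^{-G_{j-1}/30},\qquad\supp q_{n,0}\subset\{r\le e^{-G_{j-1}/60}\rho_n\}.
\end{equation}
These bounds use only the ranges of the parameters.

\begin{lemma}[Separation of scales]\label{lem:sep}
Let $n$ belong to stage $j$, and let $|x-Z|\le e^{20K^2}\rho_n$.
\begin{enumerate}
\item $\bigl[\sum_{m<n}u_m-A_n'\sD(x-Z)\bigr]_x\le e^{-K^2}$.
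\item If $r\ge e^{-20K^2}\rho_n$, then $\bigl[\sum_{m>n}u_m\bigr]_x\le e^{-K^2}$.
\item If $n=\vv(j)$, then $\bigl|\sum_{m>n}u_m(x)\bigr|\le e^{-K^2}\rho_n$.
\end{enumerate}
Moreover, if $j>j_0$ and $t\le1$, then
\begin{equation}\label{eq:dormant}
\int_0^t\Lambda_{<j}\le E_j\quad\Longrightarrow\quad\Lambda_{\ge j}\le e^{-G_{j-1}/100}\text{ on }[0,t].
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:kernel}(iv), a component $m<n$ contributes $O(K|P_m|(|x-Z|/\rho_m)^{1/2})$ to (i). By Lemma~\ref{lem:kernel}(iii), a component $m>n$ of stage $i$ contributes $O(K_i|P_m|(\rho_m/r)^{1/2})$ to (ii) and $O(K_i^2|P_m|\rho_m^{1/2})$ to (iii). Now sum, using \eqref{eq:sizes} and \eqref{eq:thin}.

For \eqref{eq:dormant}, as long as $\int\Lambda_{\ge j}\le1$, distances from the axis grow by a factor of at most $e^{E_j+1}$. By \eqref{eq:thin} and Lemma~\ref{lem:kernel}(ii), $\Lambda_m\lesssim|P_m|e^{E_j-G_{i-1}/60}$ for $m$ in stage $i\ge j$. Summing and using continuity gives the claim.
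\end{proof}

\subsection{The inductive bounds}

Let $\delta_j=\sum_{j_0\le i<j}i^{-2}$, which is at most $1/10$.

\begin{proposition}[Propagation through the stages]\label{prop:induction}
The following hold for $j_0\le j\le J+1$.
\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=3em]
\item $\int_0^1\Lambda_{<j}\le K_jG_{j-1}$ and $\int_0^{s_j}\Lambda_{<j}\le E_j$. On $[1-T_j,1]$ we have $\Lambda_{<j}\le(K_jT_j)^{-1}$.
\item $A_{<j}$ is $\delta_j$-increasing. If $j>j_0$, then $A_{<j}(1-T_j)-A_{<j}(s_j)\in[G_{j-1}/50,G_{j-1}]$.
\item $|\log X_j'(z)-\log X_j'(0)|\le\delta_j$ for $|z|\le\ell_j/K_j$. If $j>j_0$, then on $I_j$
\[
\ell_jX_j'\sim\ell_jX_j'(0)+|X_j|,\qquad|X_j|\le e^{-K_j^2}\rho_{\vv(j-1)}.
\]
\end{enumerate}
\end{proposition}

The case $j=j_0$ is trivial. In the rest of this section we assume (H1)--(H3) for some $j\le J$, follow stage $j$, and deduce them for $j+1$.

By (H2), $\Sigma_j=A_{<j}(1-T_j)-A_{<j}(s_j)$. If $j>j_0$, let $s_j'\in(s_j,1-T_j)$ be the first time after $s_j$ at which $A_{<j}-A_{<j}(s_j)=\Sigma_j-3K^2$. Put $s_{j_0}'=0$. By a particle of a component we mean a trajectory starting in its initial support. Positions are measured from $Z(t)$.

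\begin{lemma}[The waiting period]\label{lem:wait}
We have $\chi_j'=X_j'(1+O(e^{-E_j}))$, and the cutoff $\vartheta$ in \eqref{eq:data} has no effect in stage $j$. A particle of stage $j$ starting at $(r,z)$ is at $(r\chi_j'(z)^{-1/2},\chi_j(z))$ at time $s_j$, up to a factor $1+O(e^{-E_j})$ in each coordinate.

If $j>j_0$, these particles start with $z\in I_j$, and $\Lambda_{\ge j}\le e^{-4K}$ on $[0,s_j']$. Along these particles, and along axis particles starting in $I_j$,
\begin{equation}\label{eq:wait}
[u-A_{<j}'\sD(x-Z)]_x\le e^{-3K}\quad\text{on }[s_j,s_j'].
\end{equation}
\end{lemma}

\begin{proof}
Since $M\lesssim K^{31/10}$, on the support of $F_n(\hat r,\hat z)$ we have
\begin{equation}\label{eq:chirange}
d_j\le\chi_j\le e^{K^7}d_j\ \text{ for trains},\qquad-\chi_j\sim K^{-10}d_j\ \text{ for the vortex}.
\end{equation}
For $j=j_0$ we have $\chi_j(z)=X_j(z)=z$ and $d_j=e^{-K^8}$, and the claims follow. Let $j>j_0$, $E=E_j$, and $G=G_{j-1}$.

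\emph{Before $s_j$.} By (H1), \eqref{eq:dormant}, and Lemma~\ref{lem:kernel}(iv), the total strain rate satisfies
\begin{equation}\label{eq:rough}
\int_0^{s_j}\|\st\|_{L^\infty}\le\int_0^{s_j}\sum_n\Lambda_n\le E+1,\qquad
|\st(x)-\st(\tilde x)|\le e^E|x-\tilde x|^{1/2}+2e^{-G/100}.
\end{equation}
Now $\log X_j'(z)=-2\int_0^{s_j}\st(t,\zeta(t,z))\dd t$ is bounded by $3E$, so it is not truncated. Axis particles starting within $e^{-20E}$ of each other remain within $e^{-17E}$. Thus \eqref{eq:rough} gives $|\phi_j-\log X_j'|\le e^{-7E}$.

By (H3), $(\log(d_j+\chi_j))'\gtrsim1/\ell_j$ on $[0,K^8\ell_j]$, and $\chi_j'\gtrsim d_j/\ell_j$ on $[-\ell_j/8,0]$. Hence $\chi_j(I_j)$ contains $[-cd_j,e^{cK^8}d_j]$. By \eqref{eq:chirange}, the supports lie over $I_j$, where $\vartheta=1$.

By \eqref{eq:thin} and Lemma~\ref{lem:kernel}(i), a particle starting at $(r,z)$ stays within $e^{-G/70}$ of $\zeta(t,z)$ until time $s_j$. By \eqref{eq:rough}, its radius is then $rX_j'(z)^{-1/2}(1+O(e^{-G/200}))$. Since $|\chi_j(z)|\ge e^{-6E}$, the statement about positions follows.

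\emph{After $s_j$.} Suppose that, up to some time $t\le s_j'$, \eqref{eq:wait} holds with $1$ on the right. By Lemma~\ref{lem:track}, the particles of a component $n$ of stage $j$ satisfy
\[
r\lesssim\rho_n\hat r\,e^{-S_n+\Sigma_j-3K^2}\lesssim e^{-K^2}\rho_n.
\]
Hence $\Lambda_n\lesssim|P_n|e^{-K^2}$. Then $\int_0^t\Lambda_{<j+1}\le KG+1\le E_{j+1}$, so \eqref{eq:dormant} applies to the later stages. This gives $\Lambda_{\ge j}\le e^{-4K}$.

By (H3) and Lemma~\ref{lem:track}, all the particles considered satisfy $|x-Z|\lesssim e^{-K^2}\rho_{\vv(j-1)}$. By Lemma~\ref{lem:kernel}(iv), the earlier stages contribute at most $G_j^Ce^{-K^2/2}$ to the left side of \eqref{eq:wait}. Continuity completes the proof.
\end{proof}

\begin{lemma}[Nominal positions]\label{lem:nominal}
Let $n$ belong to stage $j$. Suppose that $A_n$ is $1$-increasing, and that the preceding components of this stage satisfy $\sum_m\int_0^1\Lambda_m\le K^{3/2}$. Then
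\[
S_n=-Y_n(s_j),\qquad Y_n\le-2K^2\text{ on }[0,s_j'),\qquad|Y_n|\le4K^2\text{ on }[s_j',1].
\]
If $\int_0^t\Lambda_n\le\eta$ with $e^{-K}\le\eta\le K^{-1/2}$, then on $[s_j',t]$ each particle of $n$ satisfies
\[
r\sim\bar r,\qquad|x-Z-\bar x|\lesssim\eta|\bar x|,\qquad\text{where }\bar x=(\bar r,\bar z)=\rho_n(\hat re^{Y_n},\hat ze^{-2Y_n})
\]
and $(\hat r,\hat z)$ is evaluated at its starting point.
\end{lemma}

\begin{proof}
The function $A_n-A_{<j}$ has variation at most $K^{3/2}$, and $A_{<j}$ has variation at most $1/K$ on $[1-T_j,1]$. Hence $-Y_n(s_j)=\Sigma_j+O(K^{3/2})$ lies in the allowed interval. If $j>j_0$, then $Y_n(s_j')=-3K^2+O(K^{3/2})$. The bounds on $Y_n$ follow since $A_n$ is $1$-increasing.

At time $s_j$, $\bar x$ is the position given in Lemma~\ref{lem:wait}. Apply Lemma~\ref{lem:track} from that time with $A=A_n$. On $[s_j,s_j']$ the integrand is $O(e^{-3K})$. Afterwards $ce^{-5K^2}\rho_n\le\bar r\le|\bar x|\le Ce^{10K^2}\rho_n$. By continuity, the particle stays in the region of Lemma~\ref{lem:sep}(i)--(ii), where the integrand is $O(\Lambda_n+e^{-K^2})$.
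\end{proof}

\subsection{Evolution of the trains}

\begin{lemma}[Response of a train]\label{lem:train}
Let $n$ be a train of stage $j$. Suppose that $(A_m,\theta_m,p_m)$ is admissible for every train $m\le n$ of this stage. Then $b_n$ is a response to $(A_n,\theta_n,p_n)$, and
\begin{equation}\label{eq:trainbounds}
\int_0^1\Lambda_n\lesssim K^{-2},\qquad\Lambda_n(t)\lesssim\frac{K^{-2}}{|t-\theta_n|}.
\end{equation}
\end{lemma}

\begin{proof}
By induction on $n$, the preceding trains satisfy $\sum\int\Lambda_m\lesssim MK^{-2}\lesssim K^{11/10}$. Thus Lemma~\ref{lem:nominal} applies.

On $[0,s_j')$, both $\Lambda_n$ and $K|p_n|e^{-2\kappa|Y_n|}$ are at most $e^{-K}$. For later times, transport each ring $\sigma$ in \eqref{eq:train} separately. It has volume $O(\rho_n^3)$ and amplitude $O(K|p_n|e^{-2\kappa|\sigma|}/\rho_n)$. As long as $\int_0^t\Lambda_n\le K^{-1/2}$, it lies where $r\sim\rho_ne^{Y_n-\sigma}$. Lemma~\ref{lem:kernel}(ii) then gives
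\[
\Lambda_n\lesssim K|p_n|\int e^{-2\kappa|\sigma|}e^{-|Y_n-\sigma|/2}\dd\sigma\lesssim K|p_n|e^{-2\kappa|Y_n|}.
\]
By \eqref{eq:adm}, the time integral is $O(K\epsilon)=O(K^{-2})$. By continuity, this bound holds up to time $1$. The second bound in \eqref{eq:trainbounds} also follows, since $|Y_n(t')|\le|Y_n(t)|+1$ for $t'$ between $\theta_n$ and $t$.

Now use Lemma~\ref{lem:nominal} with $\eta=CK^{-2}$. The kernel in \eqref{eq:kernel} has gradient $O(|x|^{-3})$, and $|\bar x|\gtrsim\rho_ne^{|Y_n-\sigma|}$ on ring $\sigma$. Replacing the actual positions by the nominal ones changes $b_n$ by at most
\[
CK^{-2}\cdot K|p_n|\int e^{-2\kappa|\sigma|}e^{-2|Y_n-\sigma|}\dd\sigma\lesssim\kappa^2K|p_n|e^{-2\kappa|Y_n|}.
\]
The nominal value is $Kp_n$ times \eqref{eq:conv}. This proves \eqref{eq:response}.
\end{proof}

By (H1), (H2), and Lemma~\ref{lem:train}, Proposition~\ref{prop:switch} applies to the first $2M$ trains. The resulting outer strain is $\frac12$-increasing. By (H1) and \eqref{eq:trainbounds}, its oscillation on $[t_j^+,t_j^++\tau_j]$ is at most $K^2\tau_j/T_j\le\kappa$. So the reversed proposition applies to the next $2M$ trains. Consequently, all trains of the stage satisfy \eqref{eq:trainbounds}. The outer strain $A_\vv$ of the vortex is $(\delta_j+2K^{-1/2})$-increasing, and
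\begin{equation}\label{eq:plateau}
\int_0^{t_j^-}e^{Y_\vv}\lesssim\tau_j,\qquad
\int_{t_j^-}^{t_j^+}|A_\vv'|\le3K^{-1/2},\qquad
A_\vv(t_j^++\tau_j)-A_\vv(t_j^+)\ge\frac K3-1.
\end{equation}

\subsection{Formation and destruction of the vortex}

Write $\rho=\rho_\vv$. Lemma~\ref{lem:kernel}(i) gives $\Lambda_\vv\lesssim\Omega_j$ at all times.

\begin{lemma}[History of the vortex]\label{lem:vortex}
We have $\int_0^{t_j^-}\Lambda_\vv\lesssim1/K$. In the variables $(x-Z)/\rho$ and $\Omega_j(t-t_j^-)$, the function $\rho q_\vv/\Omega_j$ satisfies Setup~\ref{set:hill} with $T=G_j/3$. Moreover,
\[
\frac{\Omega_j}{10}\le b_\vv\le\frac{\Omega_j}4\quad\text{on }[t_j^-,t_j^+],\qquad
\Lambda_\vv\le e^{-K/20}\quad\text{on }[t_j^++\tau_j,1].
\]
\end{lemma}

\begin{proof}
\emph{Formation.} Lemma~\ref{lem:wait} covers the time before $s_j'$. Afterwards, as long as $\int_0^t\Lambda_\vv\le K^{-1/2}$, Lemma~\ref{lem:nominal} gives $r\lesssim\rho e^{Y_\vv}$ on the support, and hence $\Lambda_\vv\lesssim\Omega_je^{Y_\vv}$. By \eqref{eq:plateau} and continuity, $\int_0^{t_j^-}\Lambda_\vv\lesssim\Omega_j\tau_j=1/K$.

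At time $t_j^-$, the rescaled vortex is therefore the image of $f_\Hi$ under a volume-preserving map which moves each point of $\supp f_\Hi$ by $O(1/K)$. Since $f_\Hi$ is Lipschitz and both functions have the same mass, their $L^1$ distance is $O(1/K)$.

\emph{Persistence.} The bound on $a=A_\vv'/\Omega_j$ comes from \eqref{eq:plateau}, and the bound on $w$ from Lemma~\ref{lem:sep}(i) and (iii). Proposition~\ref{prop:hill}(i) gives the bounds on $b_\vv$. It also shows that $|x-Z|\lesssim G_j\rho$ on the support at time $t_j^+$.

\emph{Destruction.} Split $q_\vv(t_j^+)$ at $r=e^{-K/8}\rho$ and transport both parts. The inner part has volume $O(G_je^{-K/4}\rho^3)$. Wherever it goes, it contributes at most $G_j^Ce^{-K/12}$ to $\Lambda_\vv$.

To a particle of the outer part we apply Lemma~\ref{lem:track} from time $t_j^+$, with $A=A_\vv$. As long as its conclusion holds, the particle stays in the region of Lemma~\ref{lem:sep}(i)--(ii). The self-induced term has integral $O(1/K)$ over $[t_j^+,t_j^++\tau_j]$. After this interval, \eqref{eq:plateau} gives $r\ge e^{K/8}\rho$, so $[u_\vv]_x\lesssim\Omega_je^{-K/16}$ by Lemma~\ref{lem:kernel}(iii). By continuity these bounds persist up to time $1$. By Lemma~\ref{lem:kernel}(ii), the outer part contributes $O(\Omega_je^{-K/16})$ to $\Lambda_\vv$ on $[t_j^++\tau_j,1]$.
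\end{proof}

\subsection{Completion of the induction}

\begin{proof}[Proof of Proposition~\ref{prop:induction}]
We verify the three statements for $j+1$.

\emph{(H1).} By \eqref{eq:trainbounds} and Lemma~\ref{lem:vortex},
\[
\int_0^1\Lambda_{<j+1}\le KG_{j-1}+K^{3/2}+CG_j\le K_{j+1}G_j,\qquad
\int_0^{s_{j+1}}\Lambda_{<j+1}\le KG_{j-1}+CK^9\le E_{j+1}.
\]
On $[1-T_{j+1},1]$, all anchors of stage $j$ are at distance at least $T_j/4$. There we get $\Lambda_{<j+1}\le K^2/T_j\le(K_{j+1}T_{j+1})^{-1}$.

\emph{(H2).} The function $b_\vv$ is positive on $[t_j^-,t_j^+]$, and $|b_\vv|$ has integral $O(1/K)$ over the complement. Since $2K^{-1/2}+C/K\le j^{-2}$, the strain $A_{<j+1}$ is $\delta_{j+1}$-increasing. Between $s_{j+1}$ and $1-T_{j+1}$, the vortex contributes between $G_j/30-O(K^9)$ and $G_j/12+1$ to it. The other components contribute $O(K^{3/2})$. The total lies in $[G_j/50,G_j]$.

\emph{(H3).} By (H1) for $j+1$ and \eqref{eq:dormant},
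\begin{equation}\label{eq:later}
\Lambda_{\ge j+1}\le e^{-G_j/100}\quad\text{on }[0,s_{j+1}].
\end{equation}
Let $z\in I_{j+1}$. Then $|z|\le\ell_j/K$. Since $H_\vv=\ell_{j+1}\chi_j'(0)$, (H3) and Lemma~\ref{lem:wait} give
\[
\bigl|\log\bigl(\ell_{j+1}X_j'(z)/H_\vv\bigr)\bigr|\le\delta_j+O(e^{-E_j}).
\]
Along the axis trajectory from $z$, the total strain rate differs from $A_\vv'$ by a function with $L^1(s_j,t_j^-)$ norm $O(1/K)$. On $[s_j,s_j']$ this follows from Lemma~\ref{lem:wait}. Afterwards it follows from Lemma~\ref{lem:sep}(i), Lemma~\ref{lem:vortex}, and \eqref{eq:later}, because Lemma~\ref{lem:track} and continuity keep the particle in $|x-Z|\lesssim K^8e^{8K^2}\rho$. Thus $y(z)=(\zeta(t_j^-,z)-Z(t_j^-))/\rho$ satisfies
\begin{equation}\label{eq:yprime}
|\log(\ell_{j+1}y'(z))|\le\delta_j+O(1/K),\qquad\log(\ell_{j+1}y'(0))=O(1/K).
\end{equation}
In particular, $y(I_{j+1})\subset[-\frac14,K^{17/2}]$.

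The additional hypothesis of Proposition~\ref{prop:hill}(ii) follows from Lemma~\ref{lem:sep}(i) and \eqref{eq:later}. In the notation of that proposition, $X_{j+1}=\rho\,\sx\circ y$. The two estimates on $I_{j+1}$ follow from it and \eqref{eq:yprime}. Their constants do not depend on those of the previous stage, since $\delta_j\le1/10$. Finally, if $|z|\le\ell_{j+1}/K_{j+1}$, then $|y|\le2/K$, and
\[
|\log X_{j+1}'(z)-\log X_{j+1}'(0)|\le\delta_j+CK^{-1/2}\le\delta_{j+1}.\qedhere
\]
\end{proof}

\section{Regularity of the datum and proof of the main theorems}\label{sec:final}

Now $j_0$ is fixed, and constants may depend on it, but not on $J$. The vorticity of stage $j_0$ is bounded in every $C^k$ and has uniformly bounded support.

\begin{lemma}[Modulus of a component]\label{lem:modulus}
Let $n$ belong to a stage $j>j_0$. There is $R_n\le e^{-G_{j-1}/30}$ such that $q_{n,0}$ is supported in $\{r\sim R_n,\ z\in I_j\}$, and the modulus of continuity $\mm_n$ of its vorticity satisfies
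\begin{equation}\label{eq:modulus}
\frac{\mm_n(h)}{h^{1/3}}\lesssim\frac{|P_n|}{\ell_{j+1}^{1/3}}\min\Bigl\{\Bigl(\frac h{R_n}\Bigr)^{2/3},\Bigl(\frac{R_n}h\Bigr)^{1/3}\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=\ell_j$ for a train and $\ell=\ell_{j+1}$ for the vortex. By (H3), Lemma~\ref{lem:wait}, and \eqref{eq:chirange}, $|\chi_j|/\chi_j'\sim\ell$ on the support. There we also have
\[
1\sim\hat r^2|\hat z|=\frac{r^2|\chi_j|}{\rho_n^3\chi_j'}.
\]
Thus $r\sim R_n:=(\rho_n^3/\ell)^{1/2}$, and $R_n\le e^{-G_{j-1}/30}$ by \eqref{eq:thin}.

The functions $F_n$, $\hat r\partial_{\hat r}F_n$, and $\hat z\partial_{\hat z}F_n$ are uniformly bounded, and $|\phi_j'|\le e^{21E_j}$. Hence
\[
|q_{n,0}|+r|\nabla q_{n,0}|\lesssim\frac{|P_n|}{\rho_n}\bigl(1+R_ne^{21E_j}+R_n/\ell\bigr)\lesssim\frac{|P_n|}{\rho_n}.
\]
The vorticity is $q_{n,0}\,(-x_2,x_1,0)$, so $\mm_n(h)\lesssim|P_n|\rho_n^{-1}\min\{h,R_n\}$. Since $\rho_n=R_n^{2/3}\ell^{1/3}$, this gives \eqref{eq:modulus}.
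\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}(ii)]
Let $u^J$ be the solution with stages $j_0,\dots,J$. By \eqref{eq:sizes} and the choice of scales,
\begin{equation}\label{eq:cost}
\sum_{\text{stage }j}|P_n|\,\ell_{j+1}^{-1/3}\lesssim\frac{K_j^2G_j}{T_j\ell_{j+1}^{1/3}}\lesssim G_{j-1}e^{Cj\log j}.
\end{equation}
Pass to a subsequence of $J$ along which the parameters of every stage converge. By \eqref{eq:modulus} and \eqref{eq:cost}, for each $\alpha<1/3$ the $C^\alpha$ norms of the stages have a summable bound independent of $J$. Hence the initial vorticities converge in each such $C^\alpha$ to a compactly supported $\om_0$, and $u_0^J\to u_0$ in $L^2\cap C^{1,\alpha}$. The supports of the stages shrink to the origin, so $\om_0$ is smooth elsewhere. By elliptic regularity, $u_0$ belongs to the class \eqref{eq:class}.

Integrating \eqref{eq:modulus} and passing to the limit gives
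\[
\cD(N)\lesssim1+\sum_{j>j_0}G_{j-1}e^{Cj\log j}\min\bigl\{1,e^{(N-G_{j-1}/30)/3}\bigr\}.
\]
The terms with $G_{j-1}\ge60N$ have a bounded sum. In the others, $G_{j-1}<60N$ and $j\lesssim\sqrt{\log N}$. This proves \eqref{eq:growth}.

Let $u$ be the classical solution with datum $u_0$. The energy estimate for $u^J-u$, which involves only $\|\nabla u\|_{L^\infty}$, shows that $u^J\to u$ in $L^2$, uniformly on compact subintervals of $[0,T_*)$.

Suppose that $T_*>1$. As long as $\|\nabla(u^J-u)\|_{L^\infty}\le1$ and $t\le1$, the norms $\|u^J\|_{C^{1,\alpha}}$ are bounded uniformly in $J$. Interpolation then shows that $\|\nabla(u^J-u)\|_{L^\infty}$ is small for large $J$. By continuity, $\nabla u^J$ is uniformly bounded on $[0,1]$. But (H2) for $J+1$ gives
\[
\int_0^1\|\nabla u^J\|_{L^\infty}\dd t\ge A_{<J+1}(1)\ge\frac{G_J}{50}-1\to\infty.
\]
This contradiction proves $T_*\le1$.

On the other hand, (H1) and \eqref{eq:dormant} bound the vorticity of $u^J$ by $Ce^{E_j}$ on $[0,s_j]$. The bound passes to $u$, so \eqref{eq:bkm} gives $T_*\ge s_j$ for every $j$. Since $s_j\to1$, we conclude that $T_*=1$.
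\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Subadditivity of $\mm$ gives $|q_0|\le2\mm(h)/h$ where $r\ge h$. The rest of the support has volume at most $Ch^2$, so $q_0^*(Ch^2)\le2\mm(h)/h$. Thus \eqref{eq:Dg} implies \eqref{eq:Lg}.

Assume \eqref{eq:Lg} with $\gamma\le1$. The rearrangement of $q_0\mathbf 1_{\{r\ge e^{-N}\}}$ is at most $\min\{q_0^*,Ce^N\}$. Splitting the integral at $V=e^{-3N}$, we get
\[
\cW(N)\lesssim1+\int_{e^{-3N}}^1V^{-2/3}q_0^*(V)\dd V\lesssim1+N.
\]
Hence \eqref{eq:osgood} holds, and (i) follows from Theorem~\ref{thm:quant}(i).

For (ii), take the datum of Theorem~\ref{thm:quant}(ii). The integral in \eqref{eq:Dg} equals $\int_0^\infty(1+N)^{-\gamma}\dd\cD(N)$, which is finite for every $\gamma>1$ by \eqref{eq:growth}. Since $T_*=1$, \eqref{eq:bkm} holds.
\end{proof}

\end{document}
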